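# Exact bipartite matching in $n^{4/9+o(1)}$ semi-streaming passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute an exact maximum-weight bipartite matching, for polynomially bounded integer weights, in $n^{4/9+o(1)}$ passes and $\tilde O(n)$ space. The previous bounds were $\tilde O(\sqrt m)$ passes with weights and $n^{2/3+o(1)}$ passes without them. The main ingredient is an approximation algorithm that uses $\tilde O(\varepsilon^{-1/2})$ passes, improving on $\tilde O(\varepsilon^{-1})$.

## 1. Introduction

A semi-streaming algorithm makes passes over the $m$ edges of a simple $n$-vertex graph, presented in arbitrary order, and uses $\tilde O(n)$ bits. Here $\tilde O$ hides powers of $\log n$. The relevant earlier bounds for bipartite matching are the following.

| Problem | Passes | Space | Source |
|---|---|---|---|
| Exact, weighted | $\tilde O(\sqrt m)$ | $\tilde O(n)$ | Liu, Song, Zhang, Zhang, Zhou [1] |
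| Exact, unweighted | $n^{3/4+o(1)}$ | $\tilde O(n)$ | Assadi, Jambulapati, Jin, Sidford, Tian [2] |
| Exact, unweighted | $n^{2/3+o(1)}$ | $\tilde O(n)$ | Hoppenworth, Li, Mahabadi, Tarnawski [3] |
| High-accuracy min-cost flow | $\tilde O(\sqrt n)$ | $\tilde O(n^{3/2})$ | van den Brand, Song, Weng [4] |
| $(1-\varepsilon)$-approximate, unweighted | $\tilde O(1/\varepsilon)$ | $\tilde O(n)$ | [2] |

Exact matching requires $\Omega(\log n/\log\log n)$ passes [5].

**Theorem 1.** In a bipartite graph with weights in $\{0,\dots,W\}$, where $W\le\mathrm{poly}(n)$, a maximum-weight matching can be found with high probability in $\tilde O(n)$ space, using either

- (a) $n^{4/9+o(1)}$ passes, or
- (b) $\tilde O(\sqrt n)$ passes and polynomial time.

Part (a) uses the shortest-path algorithm of [3] as a black box. Part (b) does not.

For weights $c\in[0,1]^E$, a vector $x\in\mathbb R^V$ and an edge $e=uv$, define the *slack* $s_e(x)=x_u+x_v-c_e$. A *cover* is a vector $x\ge0$ whose slacks are all nonnegative. By Egerváry's theorem, the maximum weight $\mathrm{OPT}$ of a matching equals the minimum of $\mathbf 1^\top x$ over covers. This minimum is attained in $[0,1]^V$.

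**Theorem 2.** Let the weights $c\in[0,1]^E$ of a bipartite graph be binary fractions of $O(\log n)$ bits, and let $n^{-2}\le\varepsilon\le1$. There is a polynomial-time algorithm using $O(\varepsilon^{-1/2}\log^5n)$ passes and $\tilde O(n)$ space that, with probability at least $1-2^{-n}$, returns a matching $M$ and a cover $\hat x\in[0,3]^V$ with
$$\mathbf 1^\top\hat x\le c(M)+\varepsilon n .$$

**Corollary 3.** For $1/n\le\varepsilon<1$, a $(1-\varepsilon)$-approximate maximum-cardinality bipartite matching can be found with high probability in $\tilde O(\varepsilon^{-1/2})$ passes and $\tilde O(n)$ space.

### Approach

We follow a regularized path towards an optimal cover, optimizing in memory over the stored edges. The difficulty is that the slack of an unstored edge may drop suddenly.

For each scale $2^{-j}$, we attach a unit vector to every vertex. Endpoints of edges whose slack is small at that scale must have correlated vectors. We regularize the Gram matrices by von Neumann entropy and encode $x$ in complex phases of the vectors. This gives each vertex a *position*, and the total squared movement of the positions over $T$ steps is $\tilde O(n/T)$.

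This bound has two consequences.

- Only $\tilde O(n/T)$ vertices ever move abruptly. A trust region limits the loss at each of them to $\tilde O(1/T)$, so the total error is $\tilde O(n/T^2)$.
- The whole trajectory has an approximate description of $\tilde O(n)$ bits. If the constraints have random thresholds, a union bound shows that only $\tilde O(n)$ of them need to be stored.

Several ideas have precedents. Lee and Sidford [6] define a barrier of complexity $\tilde O(n)$ through an auxiliary optimization. Entropy measures connectivity in the cut-matching game of [7]. Sampling constraints and taking a union bound over dual solutions follows Clarkson [8] and Assadi [9]. Taking long steps, stopping early and finishing with augmenting paths follows [10, 11], and the last two steps are used for streams in [2]. Section 8 adapts cost scaling [12].

### Quoted results

Besides textbook convex optimization, we use the following.

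**(E1)** [3, Theorem 1]. Exact single-source shortest paths in a digraph with nonnegative, polynomially bounded integer lengths can be computed with high probability in $n^{1/3+o(1)}$ passes and $\tilde O(n)$ space.

**(E2)** (Bellare–Rompel [13]). If $k\ge4$ is even and $X$ is a sum of $k$-wise independent $[0,1]$-valued variables, then
$$\Pr[|X-\mathbb EX|\ge a]\le 8\big((k\,\mathbb EX+k^2)/a^2\big)^{k/2}.$$

**(E3)** (Johnson–Lindenstrauss [14]). Any $q$ unit vectors can be mapped to dimension $O(\eta^{-2}\log q)$ while preserving all inner products to within $\eta$. The complex case follows by applying the real case to real and imaginary parts.

## 2. The approximation algorithm

We assume the bipartition is known, since it can be found in one pass. In an edge $uv$, the vertex $u$ is on the left.

### Parameters

Let $\ell$ be the least power of two with $\ell\ge C_0\log_2n$, for a sufficiently large constant $C_0$. In Sections 2–6, constants hidden by $O(\cdot)$ do not depend on $C_0$.

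Let $\mu=2^{-J}$ be the largest power of $1/4$ that is at most $\varepsilon/\ell^4$. Set
$$\gamma=\frac1{8\ell},\qquad \eta=\frac\gamma{400},\qquad \rho=\frac{\sqrt\mu}{\ell},\qquad r=\frac{\gamma\rho}2,\qquad \delta=\frac r4,\qquad \tau_t=(1+\delta)^t .$$
Let $T$ be the least integer with $\tau_T\ge1/\mu$. Then
$$J=O(\ell),\qquad \delta T=O(\ell),\qquad T=O(\varepsilon^{-1/2}\ell^5),\qquad \delta\rho=\frac{\mu}{64\ell^3}. \tag{1}$$
Put $N=n+(J+1)n\ln n=O(n\ell^2)$ and $\Xi=2n/\mu+N$. The rounding precision $\nu$ is the largest power of two that is at most $\delta r/(4T\Xi)$. Thus $1/\mathrm{poly}(n)\le\nu\le\min(r,\mu)/2$.

### Random thresholds

Let $k=\Theta(n\ell^8)$ be even, with a constant chosen in Section 6. Store a uniformly random polynomial of degree less than $k$ over $\mathbb F_{2^\ell}$. Evaluate it at the name of an edge $e$, and let $\zeta_e\in\{0,\dots,\ell\}$ be the number of leading zero bits of the result. Define
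$$\xi_e=\tfrac14-\gamma\zeta_e\in[\tfrac18,\tfrac14].$$
These thresholds are $k$-wise independent. Since $\Pr[\zeta_e\ge a]=2^{-a}$ for $a=0,\dots,\ell$, every real $\theta$ satisfies
$$\Pr[\xi_e\le\theta+\gamma]\le2\Pr[\xi_e\le\theta]+2^{-\ell}. \tag{2}$$

### States

A *state* is a tuple $z=(x,Q^0,\dots,Q^J)$, where $x\in[0,1]^V$ and each $Q^j$ is a real positive semidefinite $V\times V$ matrix with unit diagonal. These matrices will be represented implicitly.

Let $\psi(a)=\max(0,1-a)^2$. For $e=uv$, define the convex functions
$$h_e(z)=\max_{0\le j\le J}\big[\psi(2^js_e(x))-Q^j_{uv}\big],\qquad g_e(x)=-s_e(x)/\rho .$$
The objective at time $t$ is
$$f_t(z)=\tau_t\mathbf 1^\top x+R(z),\qquad R(z)=\tfrac12\|x\|_2^2+\sum_j\operatorname{tr}(Q^j\ln Q^j).$$
The eigenvalues of $Q^j$ are nonnegative and sum to $n$. Hence $0\le R\le N$, and $0\le f_t\le\Xi$ for $t\le T$.

Two facts follow directly from the definitions and $Q^j_{uv}\le1$.

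**(F1)** If $h_e(z)\le\frac14$, then $2^js_e(x)\ge-\frac18$ for every $j$. Moreover, $Q^j_{uv}\ge\frac12$ whenever $2^js_e(x)\le\frac18$.

**(F2)** For $y\in[0,1]^V$, let $y^+=(y,\mathbf 1\mathbf 1^\top,\dots,\mathbf 1\mathbf 1^\top)$. If $s_e(y)\ge0$, then $h_e(y^+)\le0$ and $g_e(y)\le0$.

### The iteration

Start with $z_0=(\mathbf 1,I,\dots,I)$, with $x_0=\bar x_0=\mathbf 1$, and with empty edge sets $H_1,K_1$. Initially no vertex is marked. For $t=1,\dots,T$, do the following.

1. **Optimize in memory.** Let $\mathcal C_t$ be the set of states satisfying
$$h_e(z)\le\xi_e\quad(e\in H_t),\qquad g_e(x)\le\xi_e\quad(e\in K_t).$$
Let $z_t=(x_t,Q_t^0,\dots,Q_t^J)$ minimize $f_t$ over $\mathcal C_t$, subject to $\|x-\bar x_{t-1}\|_\infty\le r$. Compute $\bar x_t\in[0,1]^V\cap\nu\mathbb Z^V$ with $\|\bar x_t-x_t\|_\infty\le\nu$. Also build a deterministic evaluator that, given an edge $e$, returns $\tilde h_e$ with $|\tilde h_e-h_e(z_t)|\le\gamma$.

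2. **Mark (one pass).** When an edge $e\notin H_t$ arrives with both endpoints unmarked and $\tilde h_e\ge\xi_e-\gamma$, permanently mark both endpoints. Let $U_t$ be the set of marked vertices after this pass. Let $E_t$ be the set of edges with no endpoint in $U_t$.

3. **Store (one pass).** Set
$$H_{t+1}=H_t\cup\{e\in E_t:\tilde h_e\ge\xi_e-4\gamma\},\qquad K_{t+1}=\{e\in E:g_e(\bar x_t)\ge\xi_e-\gamma\}.$$

Return a maximum-weight matching $M$ of $H_T\cup K_T$, together with
$$\hat x=\bar x_T+\mu\mathbf 1+\rho\mathbf 1_{U_T}\ \in\ [0,3]^V\cap\nu\mathbb Z^V .$$

The exact minimizer $z_t$ appears only in the analysis. Section 7 implements Step 1. Until then we impose no memory limit. Sections 3–5 hold for **every** choice of thresholds in $[\frac18,\frac14]$.

Set $U_0=\emptyset$ and $E_0=E$, and let $\mathcal C_0$ be the set of all states.

**Lemma 4.** Every program in Step 1 is feasible. For $0\le t\le T$:

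- (a) $g_e(x_t)\le\xi_e$ for all $e\in E$;
- (b) $h_e(z_t)\le\xi_e$ for all $e\in E_t\cup H_{t+1}$;
- (c) $h_e(z_t)\le\xi_e-3\gamma$ for all $e\in E_t\setminus H_{t+1}$.

In particular, $z_{t-1}\in\mathcal C_t$ and $z_t\in\mathcal C_{t-1}$ for $t\ge1$.

*Proof.* At $t=0$ we have $h_e=0$ and $g_e<0$, which gives all three claims. The claims at $t-1$ show that $z_{t-1}$ is feasible for program $t$.

Claim (a) is a constraint when $e\in K_t$. Otherwise
$$g_e(x_t)\le g_e(\bar x_{t-1})+2r/\rho\le(\xi_e-\gamma)+\gamma .$$
Claim (b) is a constraint when $e\in H_t$. An edge of $E_t\setminus H_t$ caused no marking, so it has $\tilde h_e<\xi_e-\gamma$. This proves (b), because $H_{t+1}\subseteq H_t\cup E_t$. Claim (c) follows from Step 3. The last assertion follows from (a), (b) and the fact that the sets $H_t$ only grow. ∎

## 3. Optimality conditions

For Hermitian matrices $X\succeq0$ and $Y\succ0$ of equal trace, let $S(X\|Y)=\operatorname{tr}(X\ln X-X\ln Y)$. We use the standard inequality
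$$\|X^{1/2}-Y^{1/2}\|_F^2\le S(X\|Y). \tag{3}$$
To prove it, apply $a\ln(a/b)\ge2a-2\sqrt{ab}$ to each eigenvalue $a$ of $X$ and each eigenvalue $b$ of $Y$. Weight each inequality by the squared modulus of the inner product of the two eigenvectors. Summing gives $S(X\|Y)\ge2\operatorname{tr}X-2\operatorname{tr}(X^{1/2}Y^{1/2})$, which is (3).

**Lemma 5.** For each $0\le t\le T$, there are multipliers $\alpha^j_e\ge0$ (depending on $t$) and a vector $\beta_t$ with the following properties.

- (a) Each $Q^j_t$ is positive definite and entrywise nonnegative. The off-diagonal entries of $\ln Q^j_t$ equal $\alpha^j_e/2$ on edges $e$, and are zero elsewhere.
- (b) $\|\beta_0\|_1=2n$, and $\beta_t^\top(x_t-\bar x_{t-1})=r\|\beta_t\|_1$ for $t\ge1$.
- (c) Every $z=(x,Q^0,\dots,Q^J)\in\mathcal C_t$ satisfies
$$f_t(z)+\beta_t^\top x\ \ge\ f_t(z_t)+\beta_t^\top x_t+B_t(z), \tag{4}$$
where
$$B_t(z)=\tfrac12\|x-x_t\|_2^2+\sum_jS(Q^j\|Q_t^j)+\sum_{j,e}\alpha^j_e\min\Big\{4^j\big(s_e(x)-s_e(x_t)\big)^2,\ \tfrac19\Big\}.$$

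*Proof.* For $t=0$, take $\alpha=0$ and $\beta_0=-2\cdot\mathbf 1$. Then (4) is an equality.

Let $t\ge1$, and let $X_t=\{x\in[0,1]^V:\|x-\bar x_{t-1}\|_\infty\le r\}$. The state $(1-\frac r2)z_{t-1}+\frac r2z_0$ has its vector in $X_t$. By convexity, it satisfies every edge constraint with margin at least $r/16$.

Slater's theorem therefore gives nonnegative multipliers, satisfying complementary slackness, such that $z_t$ minimizes
$$L(z)=f_t(z)+\sum_j\sum_{e=uv\in H_t}\alpha^j_e\big[\psi(2^js_e(x))-Q^j_{uv}-\xi_e\big]+\sum_{e\in K_t}\alpha'_e\big[g_e(x)-\xi_e\big]$$
over all states with $x\in X_t$. Put $\alpha^j_e=0$ for $e\notin H_t$. Evaluating $L$ at the Slater point gives
$$\|\alpha\|_1+\|\alpha'\|_1\le16\,\Xi/r. \tag{5}$$
The function $L$ separates into a function of $x$ and functions of the individual matrices.

*The matrices.* Let $A^j$ be the symmetric matrix with entries $\alpha^j_e/2$ on edges and zero elsewhere. Then $Q^j_t$ minimizes $\operatorname{tr}(Q\ln Q)-\langle A^j,Q\rangle$ over positive semidefinite matrices with unit diagonal. At a singular matrix, the derivative towards $I$ is $-\infty$. So $Q_t^j\succ0$, and stationarity gives
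$$\ln Q^j_t=A^j+D^j\qquad\text{with $D^j$ diagonal}. \tag{6}$$
A matrix with nonnegative off-diagonal entries has an entrywise nonnegative exponential. This proves (a). By (6), replacing $Q^j_t$ with another unit-diagonal matrix $Q^j$ increases $L$ by exactly $S(Q^j\|Q^j_t)$.

*The vector.* Let $\varphi(x)$ be the part of $L$ that depends on $x$. It is convex and differentiable. At $x_t$, its negative gradient is the sum of an outward normal to $[0,1]^V$ and an outward normal $\beta_t$ to the box of radius $r$ around $\bar x_{t-1}$. This gives (b), and also
$$(\nabla\varphi(x_t)+\beta_t)^\top(x-x_t)\ge0\qquad\text{for all }x\in[0,1]^V.$$

Suppose $\alpha_e^j>0$, and put $a=2^js_e(x_t)$. Complementary slackness and (a) give $\psi(a)\ge\xi_e\ge\frac18$, so $a\le\frac23$. The remainder $\psi(a+\theta)-\psi(a)-\psi'(a)\theta$ equals $\theta^2$ for $\theta\le\frac13$, and is nondecreasing for $\theta\ge0$. It is therefore at least $\min(\theta^2,\frac19)$.

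Adding these contributions gives $L(z)+\beta_t^\top x\ge L(z_t)+\beta_t^\top x_t+B_t(z)$ for every state $z$. Finally, $L\le f_t$ on $\mathcal C_t$, with equality at $z_t$. ∎

For $t\ge1$, define
$$d_t=B_{t-1}(z_t),\qquad d=\sum_{t=1}^Td_t .$$

## 4. Vertex positions

Given a state $z$, let $Z^j$ be the diagonal unitary matrix with entry $\exp(\mathrm i2^jx_v)$ at each left vertex $v$ and $\exp(-\mathrm i2^jx_v)$ at each right vertex $v$. Put $\Theta^j=Z^jQ^j(Z^j)^*$. For an edge $uv$,
$$\Theta^j_{uv}=Q^j_{uv}\exp\big(\mathrm i2^j(x_u+x_v)\big).$$
Let $p_v^j$ be row $v$ of $(\Theta^j)^{1/2}$. These rows are unit vectors, and $\langle p^j_u,p^j_v\rangle=\Theta^j_{uv}$.

Define the *position* of a vertex $v$ and the *signature* of an edge $e=uv$ by
$$\pi_v(z)=(x_v,p_v^0,\dots,p_v^J),\qquad \sigma_e(z)=(x_u+x_v,\Theta^0_{uv},\dots,\Theta^J_{uv}).$$
For any two states,
$$\|\sigma_e(z)-\sigma_e(z')\|_\infty\le\|\pi_u(z)-\pi_u(z')\|_2+\|\pi_v(z)-\pi_v(z')\|_2 . \tag{7}$$
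Write $m_{v,t}=\|\pi_v(z_t)-\pi_v(z_{t-1})\|_2$.

**Lemma 6.** $\sum_vm_{v,t}^2\le36\,d_t$.

*Proof.* Fix $j$. Write $Q,Z$ for the matrices at time $t-1$ and $Q',Z'$ for those at time $t$. Let $\alpha_e$ be the multipliers at time $t-1$ and scale $j$. Put $Y=Z^*Z'$ and $\theta_e=2^j(s_e(x_t)-s_e(x_{t-1}))$.

By unitary invariance, the triangle inequality and (3),
$$\|Z'Q'^{1/2}Z'^*-ZQ^{1/2}Z^*\|_F^2\le2S(Q'\|Q)+2S(YQY^*\|Q).$$
The matrices $YQY^*$ and $Q$ have the same spectrum. Lemma 5(a) therefore gives
$$S(YQY^*\|Q)=\sum_{u,v}\big(1-Y_{uu}\overline{Y_{vv}}\big)Q_{uv}(\ln Q)_{vu}=\sum_{e=uv}\alpha_eQ_{uv}(1-\cos\theta_e).$$
Now use $Q_{uv}\le1$ and $1-\cos\theta\le18\min(\theta^2,\frac19)$. Summing over $j$ and adding $\|x_t-x_{t-1}\|_2^2$ proves the lemma. ∎

The next lemma shows that a coarse signature determines the constraint value, even when the slack is tiny. The phases reveal the slack one scale at a time.

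**Lemma 7.** Let $z,z'$ be states with entrywise nonnegative matrices. If $h_e(z)\le\frac14$ and $\|\sigma_e(z)-\sigma_e(z')\|_\infty\le\eta$, then $|h_e(z)-h_e(z')|<\gamma$.

*Proof.* Let $e=uv$, $s=s_e(x)$ and $\Delta=s_e(x')-s$. Then $|\Delta|\le\eta$. Since $Q^j_{uv}=|\Theta^j_{uv}|$ in both states, this entry changes by at most $\eta$.

Call $j$ *small* if $2^js\le\frac18$. The small indices form an initial segment of $\{0,\dots,J\}$. For small $j$, (F1) gives $Q^j_{uv}\ge\frac12$. The triangle inequality gives $Q^j_{uv}\,|1-\exp(\mathrm i2^j\Delta)|\le2\eta$. Hence
$$|1-\exp(\mathrm i2^j\Delta)|\le4\eta .$$

We claim that $2^j|\Delta|\le7\eta$ for every small $j$. This holds for $j=0$. If it holds for $j-1$, then $2^j|\Delta|\le14\eta\le\pi$. Since $|1-\exp(\mathrm i\theta)|\ge2|\theta|/\pi$ on $[-\pi,\pi]$, we obtain $2^j|\Delta|\le2\pi\eta\le7\eta$.

Now consider any $j$.

- Suppose $2^js\le2$. Either $j\le3$ or $j-4$ is small, so $2^j|\Delta|\le112\eta$. By (F1), both $2^js$ and $2^j(s+\Delta)$ are at least $-\frac12$. On that range $\psi$ is $3$-Lipschitz, so its value changes by at most $336\eta$.
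- Suppose $2^js>2$. Since $s\le2$, some $j'$ with $0\le j'<j$ satisfies $1<2^{j'}s\le2$. The first case gives $|\Delta|\le112\eta s\le s/2$. Thus $\psi$ vanishes at both $2^js$ and $2^j(s+\Delta)$.

Every term in the maximum defining $h_e$ changes by at most $337\eta<\gamma$. ∎

**Lemma 8.** $|U_T|\le144\,d/\eta^2=O(\ell^2d)$.

*Proof.* Suppose $e=uv$ causes marking at time $t$. Then $e\in E_{t-1}\setminus H_t$, so $h_e(z_{t-1})\le\xi_e-3\gamma$ by Lemma 4(c). Also $h_e(z_t)\ge\xi_e-2\gamma$. Lemma 7 and (7) imply $m_{u,t}+m_{v,t}>\eta$, and hence $m_{u,t}^2+m_{v,t}^2\ge\eta^2/2$.

The edges that cause marking are vertex-disjoint. By Lemma 6, there are at most $72d_t/\eta^2$ of them at time $t$. Each marks two vertices. ∎

## 5. Total movement and accuracy

Let $a_t=\mathbf 1^\top x_t-\mathrm{OPT}$. This quantity may be negative.

First, $\hat x$ is a cover. An edge of $E_T$ has $s_e(x_T)\ge-\mu/8$, by Lemma 4(b) and (F1) with $j=J$. Every other edge has a marked endpoint and satisfies $s_e(x_T)\ge-\rho/4$, by Lemma 4(a). Rounding changes each slack by at most $2\nu\le\mu$. Thus all slacks of $\hat x$ are nonnegative, and
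$$\mathrm{OPT}\le\mathbf 1^\top\hat x\le\mathbf 1^\top x_T+2\mu n+\rho|U_T| . \tag{8}$$

**Lemma 9.** $d=O(\delta n\ell^3)$ and $\|\beta_T\|_1=O(n\ell^3)$.

*Proof.* **Step 1: $\tau_ta_t\le2N$.** We show by induction that $\Gamma_t:=\tau_ta_t+R(z_t)\le2N$. Initially $\Gamma_0\le3n/2$.

Let $y\in[0,1]^V$ be an optimal cover. The state $(1-2\delta)z_{t-1}+2\delta y^+$ is feasible for program $t$, by (F2), Lemma 4 and $2\delta+\nu\le r$. Convexity and $R\ge0$ give
$$\Gamma_t\le(1-2\delta)(1+\delta)\Gamma_{t-1}+2\delta N\le(1-\delta)2N+2\delta N=2N .$$

**Step 2: telescoping.** By Lemma 4, we may apply (4) at time $t-1$ to $z_t$, and at time $t$ to $z_{t-1}$. Adding the two inequalities and dropping $B_t(z_{t-1})\ge0$ gives
$$d_t\le\delta\tau_{t-1}(a_{t-1}-a_t)+(\beta_{t-1}-\beta_t)^\top(x_t-x_{t-1}). \tag{9}$$
The trust region and Lemma 5(b) give
$$\beta_{t-1}^\top(x_t-x_{t-1})\le(r+\nu)\|\beta_{t-1}\|_1,\qquad \beta_t^\top(x_t-x_{t-1})\ge(r-\nu)\|\beta_t\|_1 .$$
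The second application of (4) also shows that $\beta_t^\top(x_t-x_{t-1})\le\Xi$. Hence $\|\beta_t\|_1\le2\Xi/r$, a bound that holds for $t=0$ too. So when we sum (9) over $t$, the terms containing $\nu$ contribute at most $4T\nu\Xi/r\le\delta$. We obtain
$$d+r\|\beta_T\|_1\le\delta+2rn+\delta\sum_{t=1}^T\tau_{t-1}(a_{t-1}-a_t).$$

Summation by parts, Step 1, (8) and $\tau_{T-1}<1/\mu$ give
$$\sum_{t=1}^T\tau_{t-1}(a_{t-1}-a_t)=a_0+\sum_{t=1}^{T-1}(\tau_t-\tau_{t-1})a_t-\tau_{T-1}a_T\le3n+2N\delta T+\frac{\rho|U_T|}{\mu}.$$
Using (1) and Lemma 8,
$$d+r\|\beta_T\|_1\le O(\delta n\ell^3)+\frac{|U_T|}{64\ell^3}\le O(\delta n\ell^3)+O(d/\ell).$$
For large $C_0$, the last term is at most $d/2$. Both claims follow, since $r=4\delta$. ∎

**Lemma 10.** $\mathbf 1^\top\hat x\le c(M)+\varepsilon n$.

*Proof.* Let $y\in[0,1]^V$ be an optimal cover of the stored graph $H_T\cup K_T$. Then $\mathbf 1^\top y=c(M)$, and $y^+\in\mathcal C_T$ by (F2). Applying (4) to $y^+$ and dividing by $\tau_T\ge1/\mu$ gives
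$$\mathbf 1^\top x_T\le c(M)+\mu\big(N+\|\beta_T\|_1\big)=c(M)+O(\mu n\ell^3).$$
Lemmas 8 and 9 give $\rho|U_T|=O(\rho\delta n\ell^5)=O(\mu n\ell^2)$. By (8),
$$\mathbf 1^\top\hat x-c(M)=O(\mu n\ell^3)=O(\varepsilon n/\ell).$$
This is at most $\varepsilon n$ for large $C_0$. ∎

## 6. Few edges are stored

The iterates depend on the thresholds, so we need a bound that is uniform over trajectories.

**Lemma 11.** Let $\mathcal F$ be a family of at most $2^{k/2}$ functions $E\to\mathbb R$, fixed independently of the thresholds. With probability at least $1-8\cdot2^{-k/2}$, every $\phi\in\mathcal F$ has the following property:

> If $\phi(e)\le\xi_e+\gamma$ for all $e$, then at most $2500k$ edges satisfy $\phi(e)\ge\xi_e-6\gamma$.

*Proof.* Fix $\phi$. Let $Y$ count the edges with $\xi_e\le\phi(e)-2\gamma$, and let $X$ count those with $\xi_e\le\phi(e)+6\gamma$. The property can fail only if $Y=0$ and $X>2500k$. Eight applications of (2), together with $|E|\le2^\ell$, give $\mathbb EX\le256(\mathbb EY+1)$.

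If $\mathbb EY\ge8k$, then (E2) gives
$$\Pr[Y=0]\le8(9/64)^{k/2}\le8\cdot2^{-k}.$$
Otherwise $\mathbb EX\le2304k$, and (E2) gives
$$\Pr[X>2500k]\le8(2305/196^2)^{k/2}\le8\cdot2^{-k}.$$
Take a union bound over $\mathcal F$. ∎

**Lemma 12.** With probability at least $1-2^{-n}$, all the sets $H_t$ and $K_t$ have size at most $2500k$.

*Proof.* Fix the weighted graph and $\varepsilon$. Consider all runs of the algorithm, over all threshold vectors and all stream orders. We assign a short code to each run. The code is used only in this proof.

**The code.** By Cauchy–Schwarz and Lemmas 6 and 9, every run satisfies
$$\sum_{t,v}m_{v,t}\le\sqrt{36\,nTd}=O(n\ell^2).$$
Give each vertex a *checkpoint* at time $0$. Give it a new checkpoint whenever its position is at distance at least $\eta/8$ from its position at its previous checkpoint. There are $n+O(n\ell^2/\eta)=O(n\ell^3)$ checkpoints in total.

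Apply (E3) jointly to the vectors $p_v^j$ at all checkpoints. After rounding, we obtain vectors with $O(\ell^3)$ coordinates of $O(\ell)$ bits each, whose inner products are correct to within $\eta/4$.

For each checkpoint, the code records the vertex, the time, the value $x_v$ to within $\eta/8$, and these $J+1$ short vectors. It also records when each vertex is marked. Its total length is $O(n\ell^8)$ bits.

**What the code determines.** It determines all the sets $E_t$. Using the latest checkpoints of the two endpoints, it also determines every signature $\sigma_e(z_t)$ to within $\eta/8+\eta/8+\eta/4=\eta/2$. Two runs with the same code therefore have signatures within $\eta$ of each other at all times.

Associate with each run the function
$$\phi(e)=\max\{h_e(z_t):0\le t\le T,\ e\in E_t\}.$$
By Lemmas 4(b) and 7, the functions of two runs with the same code differ by at most $\gamma$ on every edge.

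**The union bound.** For each code that occurs, choose one run with that code and put its function in $\mathcal F$. Also include the functions $e\mapsto g_e(y)$ for all $y\in[0,1]^V\cap\nu\mathbb Z^V$. This family does not depend on the actual thresholds, and it has size $2^{O(n\ell^8)}$. Choose the constant in $k$ so that $|\mathcal F|\le2^{k/2}$ and $8\cdot2^{-k/2}\le2^{-n}$. Assume the event of Lemma 11.

Let $\phi$ be the function of the actual run, and let $\phi'\in\mathcal F$ be the representative of its code. Lemma 4(b) gives $\phi(e)\le\xi_e$, so $\phi'(e)\le\xi_e+\gamma$ for all $e$. Every edge of $H_{T+1}$ has $\phi(e)\ge\xi_e-5\gamma$ by Step 3, and hence $\phi'(e)\ge\xi_e-6\gamma$. Thus $|H_{T+1}|\le2500k$.

Finally, Lemma 4(a) gives $g_e(\bar x_t)\le\xi_e+2\nu/\rho\le\xi_e+\gamma$ for all $e$. Applying Lemma 11 to this function gives $|K_{t+1}|\le2500k$. ∎

## 7. Optimizing in small space

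**Lemma 13.** If $|H_t|+|K_t|=\tilde O(n)$, then Step 1 can be implemented deterministically in polynomial time and $\tilde O(n)$ bits, without reading the stream. The same bounds hold for each evaluation of $\tilde h_e$.

*Proof.* We eliminate the matrices by duality. Let $\lambda=(\alpha,\alpha',D^0,\dots,D^J)$ range over nonnegative multipliers on the stored edges and diagonal matrices $D^j$. It has $\tilde O(n)$ coordinates. With $L$ and $A^j$ defined from these multipliers as in Lemma 5, set
$$\Phi(x,\lambda)=\min_{Q^j\succeq0,\ \operatorname{tr}Q^j=n}\Big[L(x,Q^0,\dots,Q^J)+\sum_j\langle D^j,I-Q^j\rangle\Big].$$
The minimum is attained at
$$Q^j(\lambda)=\frac{n\exp(A^j+D^j)}{\operatorname{tr}\exp(A^j+D^j)},$$
and any other matrices $Q^j$ of trace $n$ exceed the minimum by $\sum_jS(Q^j\|Q^j(\lambda))$. The function $\Phi$ is convex in $x$ and concave in $\lambda$. Its gradient is explicit in terms of $x$, $\lambda$ and the entries of $Q^j(\lambda)$.

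**An approximate saddle point suffices.** Let $\lambda^*$ consist of the multipliers of Lemma 5 and the matrices $D^j$ in (6). Its coordinates are polynomially bounded. For $\alpha$ and $\alpha'$ this is (5). For $D^j$, use
$$D^j_{vv}=(Q_t^j\ln Q_t^j)_{vv}-(Q_t^jA^j)_{vv},\qquad \|Q_t^j\ln Q_t^j\|\le n\ln n .$$
Restrict $\lambda$ to a box given by these bounds. For $x\in X_t$ and $\lambda$ in this box,
$$\Phi(x,\lambda^*)\ge f_t(z_t)+\tfrac12\|x-x_t\|_2^2,\qquad \Phi(x_t,\lambda)\le f_t(z_t)-\sum_jS\big(Q^j_t\|Q^j(\lambda)\big).$$
The first inequality is strong convexity. The second uses the feasibility of $z_t$.

Consequently, a pair $(x,\lambda)$ with saddle-point gap at most $\omega$ satisfies $\|x-x_t\|_2\le\sqrt{2\omega}$. By (3), and since the square roots have operator norm at most $\sqrt n$, it also satisfies $\|Q^j(\lambda)-Q^j_t\|_F\le2\sqrt{n\omega}$. An inverse-polynomial $\omega$ is therefore enough to produce $\bar x_t$ and the evaluator.

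**Finding it.** Both domains are boxes of polynomial diameter, and the gradients are polynomially bounded. After $q$ steps, projected gradient descent–ascent with averaging has gap at most $\mathrm{poly}(n)/\sqrt q$. It stores only the current pair and a running sum. Sufficiently small inverse-polynomial errors in the gradients and iterates add at most $\omega/2$ to this bound. Thus polynomially many steps with $O(\log n)$-bit coordinates suffice.

**Evaluating matrix entries.** The matrix $A=A^j+D^j$ is symmetric, has $\tilde O(n)$ nonzero entries, and has polynomial norm. For a large enough $q=\mathrm{poly}(n)$, the matrix $I+A/q$ is entrywise nonnegative. Comparing eigenvalues gives
$$\|(I+A/q)^q-\exp A\|\le O(\|A\|^2/q)\operatorname{tr}\exp A .$$
One column of this power is obtained by $q$ sparse matrix–vector products. There is no cancellation, so floating-point numbers with $O(\log n)$-bit mantissas and exponents give inverse-polynomial relative error. Processing the columns one at a time gives the trace. Hence any entry of $Q^j(\lambda)$ can be computed to inverse-polynomial accuracy in polynomial time and $\tilde O(n)$ bits. ∎

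**Proof of Theorem 2.** Run the algorithm, aborting if a stored edge set exceeds $2500k$ edges. By Lemma 12, this happens with probability at most $2^{-n}$. Otherwise the output is correct by Section 5. The random polynomial, the stored edges and the workspace occupy $\tilde O(n)$ bits. The final matching is computed in memory by the Hungarian algorithm. The number of passes is $2T+O(1)=O(\varepsilon^{-1/2}\log^5n)$. ∎

## 8. Exact matching: proof of Theorem 1

### Reduction to perfect matching

Take two copies of the graph, exchange the sides of the second, and join each vertex to its copy by an edge of weight zero. The new graph is bipartite, and the joining edges form a perfect matching. A maximum-weight perfect matching restricts to a maximum-weight matching in each copy.

Rename the number of vertices $n$, and give an edge of weight $w_e$ the cost $b_e=W-w_e\ge0$. We seek a minimum-cost perfect matching.

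For potentials $p\in\mathbb R^V$, write $b^p_{uv}=b_{uv}-p_u-p_v$. A *$\kappa$-certificate* is a perfect matching $M$ together with potentials $p$ such that
$$b^p\ge0,\qquad b^p(M)\le\kappa .$$
It shows that $M$ is within $\kappa$ of the minimum cost. If $\kappa<1$, then $M$ is optimal by integrality. The joining edges and $p=0$ form a certificate for a power of two $\kappa=\mathrm{poly}(n)$. It suffices to halve $\kappa$ a total of $O(\log n)$ times.

**Lemma 14.** Let $F\in[\frac12,n]$ be a power of two. A $\kappa$-certificate can be converted to a $\kappa/2$-certificate by one call to Theorem 2 with $\varepsilon=F/(2n)$, followed by at most $\lfloor3F/2\rfloor$ shortest-path computations with nonnegative lengths.

*Proof.* **Approximation.** Put $\Lambda=\kappa/F$ and $c_e=\max(0,1-b^p_e/\Lambda)$. Theorem 2 gives a matching $M'$ and a cover $x$ with $\mathbf 1^\top x\le c(M')+F/2$. Discard from $M'$ the edges with $c_e=0$. Since $\mathbf 1^\top x\ge c(M)\ge n/2-F$,
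$$|M'|\ge c(M')\ge n/2-3F/2 .$$

Set $p'_v=p_v+\Lambda(\frac12-x_v)$. Every edge $e=uv$ satisfies
$$b^{p'}_e=b^p_e-\Lambda+\Lambda(x_u+x_v)\ge\Lambda s_e(x)\ge0,$$
and the first inequality is an equality on $M'$. Hence
$$b^{p'}(M')\le\Lambda\big(\mathbf 1^\top x-c(M')\big)\le\kappa/2. \tag{10}$$

**Augmentation.** Define modified costs $\bar b_e=0$ on $M'$ and $\bar b_e=b_e^{p'}$ elsewhere. Run the Hungarian algorithm for these fixed costs, starting from $M'$ and potentials $q=0$. It maintains $\bar b^q\ge0$, with equality on the current matching.

In one step, direct unmatched edges from left to right and matched edges from right to left, with lengths $\bar b^q$. Add a source with zero-length arcs to the free left vertices. Let $D$ be the distance to the nearest free right vertex; it is finite because a perfect matching exists. Put $D_v=\min(\operatorname{dist}(v),D)$. Increase $q_v$ by $D-D_v$ on the left, and decrease it by $D-D_v$ on the right.

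The triangle inequality preserves $\bar b^q\ge0$. Matched edges stay tight, because their endpoints have equal distances. A shortest path to the nearest free right vertex becomes tight, and we augment along it.

After at most $\lfloor3F/2\rfloor$ steps, we have a perfect matching $M''$ with $\bar b^q(M'')=0$. Now
$$b^{p'+q}=\bar b^q+(b^{p'}-\bar b)\ge0 .$$
The second summand is supported on $M'$, so (10) gives $b^{p'+q}(M'')\le\kappa/2$. ∎

### Precision and implementation

Each Hungarian step changes every potential by at most $D$ and increases $\mathbf 1^\top q$ by at least $D$. Throughout the phase,
$$\mathbf 1^\top q\le\bar b(M)\le b^{p'}(M)=b^p(M)+\Lambda(\mathbf 1^\top x-n/2)\le\tfrac32\kappa .$$
So each potential changes by $O(\kappa)$ in a phase, and all potentials remain polynomially bounded.

The covers lie in $\nu\mathbb Z^V$, where $\nu$ depends only on $n$ and $\varepsilon$. Also $\Lambda\ge1/n$ is a power of two. All potentials are therefore multiples of one fixed $2^{-O(\log n)}$, and the weights $c$ meet the precision requirement of Theorem 2. Every derived weight, length and orientation can be computed when its edge arrives, using $\tilde O(n)$ stored bits.

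To use (E1), scale the lengths to integers and replace each length $a$ by $(n+1)a+1$. The original distances are recovered by dividing by $n+1$ and rounding down. The new lengths are positive. One extra pass therefore verifies the distances and gives a shortest-path tree: check all triangle inequalities, and find a tight incoming arc at each reached vertex other than the source. Repeating a failed call up to $O(\log n)$ times makes all calls succeed with high probability.

### Number of passes

If shortest paths take $P$ passes, the total is
$$\tilde O\big(\sqrt{n/F}+\lfloor3F/2\rfloor P\big).$$
Taking $P=n^{1/3+o(1)}$ from (E1) and $F=\Theta(n^{1/9})$ proves part (a). Taking $F=\frac12$ requires no shortest-path computation and proves part (b). ∎

More generally, any semi-streaming shortest-path algorithm with $P\le\sqrt n$ passes gives exact matching in $\tilde O((nP)^{1/3})$ passes.

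By König's construction, a maximum-cardinality matching and one further reachability computation give a minimum vertex cover. So the $\tilde O(\sqrt m)$ bound of [1] for bipartite minimum vertex cover also improves to $n^{4/9+o(1)}$.

## 9. Multiplicative approximation: proof of Corollary 3

We use the vertex reduction idea of [2], and include a proof.

Let $C$ be the vertex set of a greedy maximal matching. It is a vertex cover with $|C|\le2\,\mathrm{OPT}$. Start with $V'=C$. In each pass, find a maximal matching $A$ between $C$ and $V\setminus V'$, and add its vertices to $V'$.

Suppose that before the pass a maximum matching of $G[V']$ has size $\mathrm{OPT}-q$. It has $q$ vertex-disjoint augmenting paths in $G$, and only their endpoints can lie outside $V'$. Let $o$ be such an endpoint. Its neighbor $v$ on the path lies in $C$. If $A$ does not match $o$, then by maximality it matches $v$, and we replace $o$ by the partner of $v$ in $A$.

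All the modified paths are augmenting paths inside the enlarged set. Each new vertex lies on at most two of them, and each path has at most two new vertices. So every path meets at most two others, and at least $q/3$ of the paths are pairwise disjoint. The deficit falls to at most $2q/3$.

After $O(\log(2/\varepsilon))$ passes, the deficit is at most $\varepsilon\,\mathrm{OPT}/2$ and $|V'|=O(\mathrm{OPT}\log(2/\varepsilon))$. If $|V'|\le\sqrt n$, store $G[V']$ and solve it exactly. Otherwise apply Theorem 2 to $G[V']$ with unit weights and accuracy $\max\{\varepsilon|C|/(4|V'|),\,|V'|^{-2}\}$. The additional loss is either at most $\varepsilon\,\mathrm{OPT}/2$, or less than one and hence zero. This takes $\tilde O(\varepsilon^{-1/2})$ passes and fails with probability at most $2^{-\sqrt n}$. ∎
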